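\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,url}
\usepackage[a4paper,textwidth=16.4cm,textheight=22.5cm,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\renewcommand{\O}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\U}{\mathcal U}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\head}[1]{\smallskip\noindent{\bf #1}}

\begin{document}

\title{The classification of $p$-groups of maximal class of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}
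\keywords{$p$-groups, maximal class, coclass theory, isomorphism problem}

\begin{abstract}
We classify the groups of maximal class of order $p^m$ for all primes $p\geq5$ and all $m\geq 6p-18$. Each of them is given by an alternating form on the $p$-th cyclotomic integers over $\Z_p$ and a polynomial of degree at most $3$ over $\F_p$. We solve the isomorphism problem for these groups. Besides the known action of units and Galois automorphisms there is one further operation, and it is given by the Jacobiator of the form. We deduce normal forms and an irredundant list, which is obtained by linear algebra from a finite table for each prime. For $p=5$ no table is needed: we write down the list and count the groups of order $5^m$ for every $m\geq16$. This is the classification asked for in Problem~14.64 of the Kourovka Notebook.
\end{abstract}

\maketitle

\section{Introduction}

\noindent A group of order $p^m$ has maximal class if its nilpotency class is $m-1$. Blackburn \cite{Bla58} developed the basic theory of these groups and classified them for $p\leq3$. The attempt to do the same for larger primes gave rise to coclass theory; see the book \cite{LGM02} and the survey \cite{DE23}. We begin with a short account of what is known.

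\head{The graph $\G_p$.}
The isomorphism types of $p$-groups of maximal class are the vertices of a graph $\G_p$, in which a non-abelian group $G$ is joined to its \emph{parent} $G/Z(G)$. There is one maximal infinite path, the \emph{mainline}. The \emph{branch} $\B_p(n)$ is the finite tree attached to the mainline group of order $p^n$, and its groups of order $p^{n+e}$ have \emph{depth} $e$. We write $\B_p(n,e)$ for the part of depth at most $e$.

\head{Skeletons.}
Leedham-Green \& McKay \cite{LM84,LGM02} constructed groups of maximal class from alternating forms on $\O=\Z_p[\theta]$, where $\theta$ is a primitive $p$-th root of unity. They described the isomorphisms between these groups by an action of the units and the Galois group of $\O$. Their construction yields the \emph{skeletons} of the branches, whose structure has been analysed by Dietrich \cite{Die10}, Dietrich \& Eick \cite{DE17}, and Cant, Dietrich, Eick \& Moede \cite{CDEM}. The skeletons determine the groups only up to an error term: almost every group of maximal class is a skeleton group modulo a normal subgroup of order at most $p^{18(p-1)}$, see \cite[Theorem 11.3.9]{LGM02}.

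\head{Frames.}
Jaikin-Zapirain \& Vera-L\'opez \cite{JVL00} applied the Lazard correspondence to groups of maximal class. Recently Eick, Komma \& Saha \cite{EKS1,EKS2} used it to enlarge the skeleton to the \emph{frame}, which contains $G/Z(G)$ for every $G$ in $\B_p(n)$ with $n>p+1$. This reduces the error term to a subgroup of order $p$. They show that units and Galois automorphisms induce isomorphisms between frame groups, and they leave open whether there are others \cite[Section 5]{EKS1}.

\head{The classification problem.}
A classification up to isomorphism has been missing even for $p=5$. For this prime there are conjectural descriptions, based on computations, by Newman \cite{New90} and by Dietrich, Eick \& Feichtenschlager \cite{DEF08}. To complete the classification is Problem~14.64 in the Kourovka Notebook \cite{Kou} and Problem~3 in Shalev's survey \cite{Sha95}. The cases $p=5$ and $p>5$ are Problems~2 and~3 in \cite{DE23}.

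In this paper we remove the error term and solve the isomorphism problem, for every $p\geq5$ and all but finitely many orders. Throughout, $p\geq5$ is a prime, $m\geq 6p-18$, and
\[ d=p-1,\qquad \ell=(p-3)/2,\qquad N=m-1,\qquad k=\lceil m/2\rceil-p+3.\]

\section{Main results}

\noindent Let $\K=\Q_p(\theta)$, $\kappa=\theta-1$ and $\p=\kappa\O$. Let $\U$ be the unit group of $\O$ and $\U_i=1+\p^i$. We write $\bar u\in\F_p^\times$ for the residue of $u\in\U$, and $\sigma_j$ for the automorphism $\theta\mapsto\theta^j$. For $c\in\F_p$ let $\omega(c)\in\Z_p$ be its Teichm\"uller representative.

A \emph{form} with values in $\O$ or $\O/\p^N$ is an alternating $\Z_p$-bilinear map $f$ on $\O\times\O$ with $f(\theta y,\theta y')=\theta f(y,y')$. It has \emph{weight at least $r$} if $f(\p^i,\p^j)\subseteq\p^{i+j+r}$ for all $i,j\geq0$. Let $M$ be the set of $\O/\p^N$-valued forms of weight at least $k$. We call $f\in M$ \emph{admissible} if its \emph{Jacobiator}
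\[J_f(y,y',y'')=f(y,f(y',y''))+f(y',f(y'',y))+f(y'',f(y,y'))\]
is zero.

\head{The groups.}
Let $f$ be admissible and $a,b\in\F_p$. Put $\Phi(T)=1+T+\dots+T^{p-1}$ and
\[L_a=\Z_p[T]\big/\big((T-1)^N,\ \Phi(T)-a(T-1)^{N-1}\big),\qquad z=(T-1)^{N-1}\in L_a.\]
The substitution $T\mapsto\theta$ identifies $L_a/\langle z\rangle$ with $\O/\p^{N-1}$ and $(T-1)L_a$ with $\p/\p^N$. Hence $f$ defines a Lie bracket on $L_a$. This Lie ring has class at most $3$, so it is a group under the Baker--Campbell--Hausdorff product. We define $G(f,a,b)$ to be the extension of this group by an element $s$ with
\[ sys^{-1}=Ty\quad(y\in L_a)\qquad\text{and}\qquad s^p=bz.\]

\head{Isomorphisms.}
We show in Section \ref{secpre} that the following definitions make sense. Define $\nu(f)\in\F_p$ by $\sum_{0\leq i<j<p}f(\theta^i,\theta^j)=2\nu(f)\kappa^{N-1}$. Choose an $\O$-valued form $F$ with $F\equiv f\bmod\p^{N-1}$, extend it $\Q_p$-bilinearly to $\K$, and put
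\[\partial f(y,y')=J_F(\kappa^{-1},y,y')\bmod\p^N.\]
Then $\partial f\in M$ and $p\,\partial f=0$. We call $f\mapsto f+t\,\partial f$ a \emph{shear}. The \emph{power polynomial} of $(f,a,b)$ is
\[q(\tau)=b+a\tau+\nu(f)\tau^2+\tfrac13\nu(\partial f)\tau^3\in\F_p[\tau].\]
For $u\in\U$ and $j\in\F_p^\times$ let $f^{u,j}(y,y')=\sigma_j^{-1}\big(u^{-1}f(u\sigma_j(y),u\sigma_j(y'))\big)$, and write $f^u=f^{u,1}$. Our first main result is proved in Sections \ref{secmark} and \ref{seciso}.

\begin{theorem}\label{thmA}
Let $p\geq5$ and $m\geq6p-18$.
\begin{enumerate}
\item[a)] The groups of maximal class of order $p^m$ are, up to isomorphism, precisely the groups $G(f,a,b)$ with $f\in M$ admissible and $a,b\in\F_p$.
\item[b)] Let $q$ be the power polynomial of $(f,a,b)$. For $t\in\F_p$, $j\in\F_p^\times$ and $u\in\U$ the formulas
\begin{equation}\label{eqsub}
f'=(f+t\,\partial f)^{u,j},\qquad q'(\tau)=j^{2-N}\bar u^{-1}\,q(t+j^{-1}\bar u\tau)
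\end{equation}
define a triple $(f',a',b')$ with $f'$ admissible and with power polynomial $q'$. The triples obtained in this way are precisely those with $G(f',a',b')\cong G(f,a,b)$.
\end{enumerate}
\end{theorem}

\head{Normal forms.}
In Section \ref{secpre} we give explicit forms $b_1,b_2,\ldots$, listed by increasing weight, such that each $f\in M$ is uniquely a sum $\sum_i\omega(c_i)b_i$. The $c_i\in\F_p$ are the \emph{digits} of $f$. The \emph{leading position} of $f\neq0$ is the least $i$ with $c_i\neq0$. The digits of weight less than $N-k-3$ form the \emph{head} of $f$. For $x\in\p^2$ put
\[(\lambda(x)f)(y,y')=f(xy,y')+f(y,xy')-xf(y,y'),\qquad \T_f=\{\lambda(x)f:x\in\p^2\}.\]
Thus $\T_f$ is the $\Z_p$-span of the $d$ forms $\lambda(\kappa^2)f,\dots,\lambda(\kappa^p)f$. A position is \emph{bound} for $f$ if it is the leading position of an element of $\T_f$. We call $f$ \emph{reduced} if its digits in all bound positions are zero. The next theorem is proved in Section \ref{secnf}.

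\begin{theorem}\label{thmB}
Let $p\geq5$ and $m\geq6p-18$.
\begin{enumerate}
\item[a)] The head has at most $(p-3)(p-5)$ digits. Whether $f$ is admissible depends only on its head, and the set of admissible heads depends only on $p$ and $m\bmod 2d$.
\item[b)] Whether position $i$ is bound depends only on the first $i-1$ digits. The orbit $\{f^u:u\in\U_1\}$ contains exactly one reduced form, the \emph{reduction} of $f$.
\item[c)] Every group $G$ of maximal class of order $p^m$ is isomorphic to some $G(f,a,b)$ with $f$ reduced. All such triples for $G$ arise from any one of them by applying the $p(p-1)^2$ substitutions \eqref{eqsub} with $u\in\omega(\F_p^\times)$ and then reducing. If $\varepsilon$ of these substitutions return $(f,a,b)$ itself, then
\[|\Aut(G)|=\varepsilon\,p^{2m-4}/|\T_f|.\]
\end{enumerate}
\end{theorem}

This yields a list that contains each isomorphism type exactly once. Start with an admissible head whose bound digits vanish. Choose the remaining digits in turn, taking $0$ in a bound position and any value otherwise, and choose any $a$ and $b$. Keep the triple if it is lexicographically least among its at most $p(p-1)^2$ equivalents.

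For $p=5$ the head is empty, and Theorem \ref{thmlist} gives the list in closed form. It has the following consequences.

\begin{theorem}\label{thmC}
\begin{enumerate}
\item[a)] For $m\geq16$ the number of groups of maximal class of order $5^m$ is as follows.
\[\begin{array}{c|cccccc}
m\bmod 8&1,\,5&3,\,7&0&2&4&6\\\hline
\text{number}\rule{0pt}{13pt}&93m-841&93m-837&\frac{189}2m-770&\frac{191}2m-769&\frac{189}2m-776&\frac{191}2m-765
\end{array}\]
\item[b)] For $n\geq16$ the branch $\B_5(n)$ has depth $n$, and $\B_5(n,n-1)\cong\B_5(n+4,n-1)$. The forest of groups of depth at least $6$ in $\B_5(n)$ is isomorphic to the forest of groups of depth at least $10$ in $\B_5(n+4)$.
\end{enumerate}
\end{theorem}

Part b) confirms, for large $n$, the periodic patterns conjectured for $\G_5$; see \cite[Section 4.2]{DE23}. The orders below $5^{16}$ lie within the range of Newman's computations \cite{New90}.

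\begin{remark}
a) The frame groups are the groups $G(f,0,0)$ with $\nu(f)=0$. If $f$ has weight at least $N/2$, then $\partial f=0$ and the first formula in \eqref{eqsub} is the action used in \cite{LM84}. In general the shear cannot be omitted. Appendix \ref{appex} shows this for infinitely many frame groups, and so answers the question in \cite[Section 5]{EKS1}.

b) For $p\geq7$ we do not give the admissible heads in closed form. For each prime they are the solutions of $2d$ finite systems of quadratic congruences, and these systems serve for all $m\geq6p-18$. We make no claim about smaller orders.
\end{remark}

\section{Preliminaries}\label{secpre}

\noindent The hypothesis on $m$ gives $k\geq2p-6$, and we use it through the inequalities
\begin{equation}\label{eqineq}
k\geq d,\qquad N-k\geq d,\qquad N-2k\leq2p-7,\qquad 3k-1\geq N.
\end{equation}

\head{Groups of maximal class.}
Let $G$ have maximal class and order $p^m$. Put $P_i=\gamma_i(G)$ for $i\geq2$ and $P_1=C_G(P_2/P_4)$. Then $P_1$ is a characteristic maximal subgroup. We need two published facts.
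\begin{enumerate}
\item[(G1)] If $s\in G\setminus P_1$, then commutation with $s$ induces an isomorphism $P_i/P_{i+1}\to P_{i+1}/P_{i+2}$ for $1\leq i<N$. Hence $C_{P_1}(s)=P_N=Z(G)$ contains $s^p$, and the conjugacy class of $s$ is $sP_2$. This holds whenever $m>p+1$; see \cite{Bla58} or \cite[Chapter 3]{LGM02}.
\item[(G2)] We have $[P_i,P_j]\leq P_{i+j+c}$ for all $i,j\geq1$, for an integer $c$ with $2c\geq m-2p+4$. This is due to Blackburn \cite{Bla58} for $p=5$. For $p\geq7$ Fern\'andez-Alcober \cite{FA95} proved $2c\geq m-2p+5$.
\end{enumerate}
Thus $[P_{i+1},P_{j+1}]\leq P_{i+j+k+1}$ for $i,j\geq0$, and $P_1$ has class at most $3<p$ by \eqref{eqineq}. We use the Lazard correspondence between $p$-groups and nilpotent Lie $p$-rings of class less than $p$. It preserves the underlying sets and the automorphisms, and it matches normal subgroups and their commutators with ideals and their brackets; see \cite[Chapter 10]{Khu98}.

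\head{Algebraic number theory.}
We have $p\O=\p^d$ and $\U=\omega(\F_p^\times)\times\langle\theta\rangle\times\U_2$, and $\exp\colon\p^2\to\U_2$ is an isomorphism. Fix $\pi\in\O$ with $\pi^d=-p$ and $\pi\equiv\kappa\bmod\p^2$. Then $\sigma_j(\pi)=\omega(j)\pi$.

\head{Forms.}
The module of forms was determined by Leedham-Green \& McKay \cite[Section 8.3]{LGM02}, and the forms $S_v$ and $B_i$ below are theirs. We rederive what we need, keeping track of weights.

View a form as a linear map on $\O\otimes_{\Z_p}\O$, and let $X$ and $Y$ denote multiplication by $\theta$ in the two factors. Symmetric polynomials in $X,Y$ act on forms by precomposition. The product $XY$ acts as $\theta$, and $W=(X-1)(Y-1)$ acts by $(Wf)(y,y')=f(\kappa y,\kappa y')$. So every symmetric polynomial acts as an element of $\O[W]$. For $y,y'\in\Z_p[T]$, antisymmetry gives
\begin{equation}\label{eqh}
f(y(\theta),y'(\theta))=(hf)(1,\theta),\qquad\text{where}\quad h=\frac{y(X)y'(Y)-y'(X)y(Y)}{Y-X}.
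\end{equation}
We have $(X-1)+(Y-1)=\kappa-W$. Hence a symmetric polynomial of order at least $n$ in $X-1$ and $Y-1$ acts as a combination of monomials $\kappa^iW^j$ with $i+2j\geq n$. These monomials raise weights by at least $n$.

For $2\leq v\leq\ell+1$ define
\[S_v(y,y')=\sigma_v(y)\sigma_{1-v}(y')-\sigma_{1-v}(y)\sigma_v(y'),\qquad w_v=\sigma_v(\kappa)\sigma_{1-v}(\kappa).\]
Then $S_v$ is a form of weight at least $0$, with $WS_v=w_vS_v$ and $S_v(1,\theta)\neq0$. The $w_v$ are distinct, because $w_v\equiv v(1-v)\kappa^2\bmod\p^3$. Put $g(W)=\prod_v(W-w_v)=\sum_{i=0}^\ell g_iW^i$, so that $g_i\in\p^{2(\ell-i)}$. Put
\[\xi_i(f)=f(\kappa^i,\kappa^{i+1})=(W^if)(1,\theta).\]

\begin{lemma}\label{lemforms}
For forms with values in $\O$ or in $\O/\p^N$ the following hold.
\begin{enumerate}
\item[a)] The map $f\mapsto(\xi_0,\dots,\xi_\ell)$ is a bijection onto the tuples with $\kappa\sum_i g_i\xi_i=0$. The sum $\sum_{0\leq i<j<p}f(\theta^i,\theta^j)$ is a fixed unit multiple of $\sum_i g_i\xi_i$.
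\item[b)] The operator $Wg(W)$ annihilates every form.
\item[c)] A form has weight at least $r$ if and only if $\xi_i\in\p^{2i+1+r}$ for $0\leq i\leq\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $\Lambda=\Z_p[T]/(T^p-1)$. Under the diagonal action, $\Lambda\wedge\Lambda$ is a free $\Lambda$-module with basis $1\wedge T^i$ for $1\leq i\leq\ell+1$. The kernel of its map onto $\O\wedge\O$ is generated by $1\wedge\Phi(T)$. Put $x_i=f(1,\theta^i)$ and $c_i=(\theta^{-i}-1)/\kappa\in\U$. Since $x_{p-i}=-\theta^{-i}x_i$, forms correspond to tuples $(x_1,\dots,x_{\ell+1})$ with $\kappa\sum_{i=1}^{\ell+1}c_ix_i=0$. Moreover
\begin{equation}\label{eqOmega}
\sum_{0\leq i<j<p}f(\theta^i,\theta^j)=\sum_{i=1}^{p-1}c_ix_i=2\sum_{i=1}^{\ell+1}c_ix_i.
\end{equation}
By \eqref{eqh} we have $x_i=(h_if)(1,\theta)$ with $h_i=(Y^i-X^i)/(Y-X)$. As $X+Y=\theta+1-W$, the polynomial $h_i$ has degree $i-1$ in $W$ and leading coefficient $\pm1$. So the change from the $x_i$ to the $\xi_i$ is invertible, and $\sum_{i=1}^{\ell+1}c_ih_i$ has degree $\ell$ and a unit as leading coefficient. The relation for $S_v$ shows that this polynomial vanishes at $w_v$. Hence it is a unit multiple of $g$.

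b) If $F$ is $\O$-valued, then a) applied to the forms $W^iF$ gives $g(W)F=0$. By a), the reductions of the $\O$-valued forms have index $p$ among the $\O/\p^N$-valued forms. On the latter $W$ is nilpotent, so it maps all of them into this invariant subgroup.

c) The condition is clearly necessary. If it holds for $i\leq\ell$, then it holds for all $i$ by b). Now apply \eqref{eqh} to $y=(T-1)^i$ and $y'=(T-1)^j$, for which $h$ has order at least $i+j-1$.
\end{proof}

In particular $\nu(f)$ is defined, and $\nu(f)=0$ if and only if $f$ lifts to an $\O$-valued form. For $0\leq i<\ell$ let $B_i$ be the $\O$-valued form with $\xi_j(B_i)=\delta_{ij}$ for $j<\ell$. Let $\eta$ be the $\O/\p^N$-valued form with $\xi_0=\dots=\xi_{\ell-1}=0$ and $\nu(\eta)=1$. By the lemma, $\pi^nB_i$ has weight $n-2i-1$, and $\eta$ has weight $N-d$. Every form with values in $\p^{N-1}$ has weight at least $N-d$.

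Let $b_1,b_2,\ldots$ be the forms $\pi^nB_i$ with $2i+1+k\leq n<N$, together with $\eta$. We order them by weight and then by $i$, with $\eta$ last among the forms of its weight. Let $M(r)\subseteq M$ consist of the forms of weight at least $r$. By the lemma, the $b_i$ of weight $r$ are a basis of the $\F_p$-space $M(r)/M(r+1)$. This justifies the definition of the digits. We also note that
\begin{equation}\label{eqnu}
\nu(f)=0\ \text{ for } f\in M(N-d+1),\qquad\text{and}\qquad M(N-1)=0.
\end{equation}

\head{The Jacobiator.}
A form in $M$ has values in $\p^{k+1}/\p^N$ and vanishes on $\p^{N-1}\times\O$, so its Jacobiator is defined. The Jacobiator is alternating and trilinear. If $f$ and $f'$ have weight at least $k$ and $f-f'$ has weight at least $r$, then
\begin{equation}\label{eqJ}
(J_f-J_{f'})(\kappa^i,\kappa^j,\kappa^l)\in\p^{i+j+l+k+r}.
\end{equation}
For $\O$-valued forms, multiplication by powers of $p$ extends all weight estimates to negative exponents.

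Now let $f$ be admissible. An $\O$-valued form $F\equiv f\bmod\p^{N-1}$ exists, and it has weight at least $k$ by Lemma \ref{lemforms}c) and \eqref{eqineq}. Both $f-F$ and the difference of two choices of $F$ have weight at least $N-d\geq N-k$. By \eqref{eqJ}, the map $\partial f$ does not depend on $F$, and $J_F(\O,\O,\O)\subseteq\p^N$. Since $\theta^{-1}\kappa^{-1}-\kappa^{-1}$ and $p\kappa^{-1}$ lie in $\O$, it follows that $\partial f$ is a form and that $p\,\partial f=0$. If $F$ has weight at least $r$, then $\partial f$ has weight at least $2r-1$.

\section{Marked groups}\label{secmark}

\noindent A \emph{marking} of a group $G$ of maximal class is a pair $(s,s_1)$ with $s\in G\setminus P_1$ and $s_1\in P_1\setminus P_2$. Every marking generates $G$. In this section we classify groups together with a marking. The passage to a Lie ring follows \cite{JVL00,EKS1}; we carry it out for $G$ itself and not only for $G/Z(G)$.

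\begin{proposition}\label{propmark}
Let $f\in M$ be admissible and $a,b\in\F_p$. Then $G(f,a,b)$ has maximal class and order $p^m$, and $(s,1)$ is a marking, where $1$ is the identity of the ring $L_a$. Every marked group of maximal class of order $p^m$ is isomorphic, as a marked group, to exactly one of these.
\end{proposition}

\begin{proof}
Put $L=L_a$ and $L^i=(T-1)^iL$. The polynomial $\Phi(T)-a(T-1)^{N-1}$ has the value $p$ at $T=1$. So $L$ is a quotient of a discrete valuation ring with uniformiser $T-1$ and residue field $\F_p$, and $|L|=p^N$. We have $T^p=1$ and $\Phi(T)L^1=0$, which gives the identifications in Section 2.

The bracket satisfies the Jacobi identity and $[L^i,L^j]\subseteq L^{i+j+k}$. Brackets of four elements lie in $L^{3k+1}=0$. Multiplication by $T$ is a Lie automorphism with $T^p=1$, and it fixes the central element $z$. Hence $G(f,a,b)$ exists and has order $p^m$. For $y\in L^i$ we have $sys^{-1}y^{-1}\equiv(T-1)y\bmod L^{i+2}$. So the group has maximal class, and $P_{i+1}=L^i$ for $i\geq0$.

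Conversely, let $(s,s_1)$ be a marking of $G$ and let $L$ be the Lie ring of $P_1$. Let $T$ act on $L$ as conjugation by $s$. By (G1) we have $T^p=1$ and $P_{i+1}=(T-1)^iL$, and $s_1$ generates $L$ as a $\Z_p[T]$-module. The fixed points of $T$ are the multiples of $z=(T-1)^{N-1}s_1$. Hence $\Phi(T)s_1=az$ and $s^p=bz$ for unique $a,b\in\F_p$.

Comparing orders shows that $y(T)\mapsto y(T)s_1$ is an isomorphism $L_a\to L$. As $z$ is central, the bracket is given by a unique form $f$. It lies in $M$ by (G2), and it is admissible. Thus $G\cong G(f,a,b)$ as marked groups, and the marked group determines the triple.
\end{proof}

This proves Theorem \ref{thmA}a). We call $(f,a,b)$ the \emph{triple of the marking}.

\begin{lemma}\label{lempow}
Let $(s,s_1)$ be a marking with triple $(f,a,b)$, and let $z=(T-1)^{N-1}s_1$. There is $\mu\in\F_p$ such that for all $\tau\in\Z$ we have
\[(s_1^\tau s)^p=Q(\tau)z,\qquad\text{where}\quad Q(\tau)=b+a\tau+\nu(f)\tau^2+\mu\tau^3.\]
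\end{lemma}

\begin{proof}
The left side is the product of $\tau s_1,\tau Ts_1,\dots,\tau T^{p-1}s_1$ and $s^p$. By the Baker--Campbell--Hausdorff formula it equals
\[bz+\tau\Phi(T)s_1+\tfrac12\tau^2\sum_{0\leq i<j<p}[T^is_1,T^js_1]+\tau^3y,\]
where $y\in L$ does not depend on $\tau$. The first three terms give $(b+a\tau+\nu(f)\tau^2)z$. The total is central by (G1), so $y$ is a multiple of $z$.
\end{proof}

We call $Q$ the \emph{polynomial of the marking}. As $p>3$, it is determined by its values. We show below that it is the power polynomial.

\section{The isomorphism problem}\label{seciso}

\noindent By Proposition \ref{propmark}, it remains to find out how the triple changes with the marking. Throughout this section $G=G(f,a,b)$ and $L=L_a$, and $(s,s_1)=(s,1)$ has polynomial $Q$. We often use that, by (G1), the $p$-th power of an element outside $P_1$ depends only on its coset modulo $P_2$.

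\begin{lemma}\label{lemuj}
Let $1\leq j\leq d$, let $\tilde u$ be a unit of the ring $L$, and let $u\in\U$ have the same image in $\O/\p^{N-1}$. Then the marking $(s^j,\tilde u)$ has form $f^{u,j}$ and polynomial $j^{2-N}\bar u^{-1}Q(j^{-1}\bar u\tau)$.
\end{lemma}

\begin{proof}
The new marking gives the identification $y(T)\mapsto y(T^j)\tilde u$. On $\O/\p^{N-1}$ and on $\p/\p^N$ this is $y\mapsto u\sigma_j(y)$, which yields the form. The new generator of the centre is $j^{N-1}\bar uz$. Finally, $\tilde u^\tau s^j\equiv(s_1^{\tau'}s)^j\bmod P_2$ if $j\tau'\equiv\bar u\tau\bmod p$, so the $p$-th power of $\tilde u^\tau s^j$ is $jQ(\tau')z$.
\end{proof}

The key step is to replace $s$ by $s_1^ts$. If $1$ could be divided by $\kappa$, then $s_1^ts$ would be conjugate to $s$ to first order. This division can be carried out in $\K$. The resulting map need not be a derivation, and the Jacobiator measures its failure to be one.

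\begin{proposition}\label{propshear}
For each $t\in\Z$ there is $s_1'\in P_1\setminus P_2$ such that the marking $(s_1^ts,s_1')$ has form $f+t\,\partial f$ and polynomial $Q(\tau+t)$.
\end{proposition}

\begin{proof}
Choose $F$ as in the definition of $\partial f$. Say that a $\Q_p$-linear map $\K\to\K$ has \emph{order at least $n$} if it maps $\p^i$ into $\p^{i+n}$ for all $i\in\Z$. Define
\[C=tF(1,\cdot),\qquad D=-tF(\kappa^{-1},\cdot),\qquad\beta=(1+C+\tfrac12C^2)\theta.\]
The orders of $C$, $D$ and $\beta-1$ are at least $k$, $k-1$ and $1$, respectively. Since $F$ is compatible with $\theta$ and $\theta\kappa^{-1}-\kappa^{-1}=1$, we have $D\theta-\theta D=C\theta$. Therefore
\[\beta(1+D)-(1+D)\theta=C\theta D+\tfrac12C^2\theta(1+D)\]
has order at least $2k-1$. By induction on $i$,
\begin{equation}\label{eqord}
(\beta-1)^i(1+D)-(1+D)\kappa^i\quad\text{has order at least }2k-2+i.
\end{equation}

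The element $s_1^ts$ acts on $L$ as $\alpha=\exp(t\operatorname{ad}s_1)T$. The form $f-F$ has values in $\p^{N-1}$, and it vanishes on $\p^i\times\p^j$ if $i+j\geq d$. So $\beta$ induces $\alpha$ both on $L/L^{N-1}=\O/\p^{N-1}$ and on $L^d=\p^d/\p^N$.

Put $s_1'=1+D(1)\in L$ and $y_i=(\alpha-1)^is_1'$. Then $y_i$ agrees with $(\beta-1)^i(1+D)(1)$ modulo $\p^{N-1}$. If $i\geq k+1$, then $y_{i-1}\in L^d$, and applying $\alpha-1$ to $y_{i-1}$ shows that the agreement holds modulo $\p^N$. Together with \eqref{eqord} and $3k-1\geq N$, this gives
\begin{equation}\label{eqy}
\begin{aligned}
y_i&\equiv(1+D)\kappa^i\bmod\p^{\min\{N-1,\,2k-2+i\}}&&\text{for all }i\geq0,\\
y_i&\equiv(1+D)\kappa^i\bmod\p^N&&\text{for }i\geq k+1.
\end{aligned}
\end{equation}

The new marking gives the identification $\varphi\colon(T-1)^i\mapsto y_i$. By \eqref{eqy}, it acts on $\p^{k+1}/\p^N$ as $1+D$, and its inverse acts there as $1-D$. Let $y=\kappa^i$ and $y'=\kappa^j$ with $0\leq i<j$. In the following calculation all discarded terms lie in $\p^{3k-2+i+j}\subseteq\p^N$. We may replace $f$ by $F$ in the terms that involve $D$, because $k\geq d$. The new form $f'$ satisfies
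\begin{align*}
f'(y,y')=\varphi^{-1}[y_i,y_j]&=(1-D)f(y+Dy,\,y'+Dy')\\
&=f(y,y')+F(Dy,y')+F(y,Dy')-DF(y,y')\\
&=f(y,y')+tJ_F(\kappa^{-1},y,y').
\end{align*}
Hence $f'=f+t\,\partial f$. Finally $y_{N-1}=z$ and $(s_1')^\tau s_1^ts\equiv s_1^{\tau+t}s\bmod P_2$, so the new polynomial is $Q(\tau+t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}b)]
Take $t=1$ in Proposition \ref{propshear} and compare the coefficients of $\tau^2$. By Lemma \ref{lempow} this gives $\nu(f+\partial f)=\nu(f)+3\mu$. So $Q$ is the power polynomial.

Applying Proposition \ref{propshear} and then Lemma \ref{lemuj} shows that \eqref{eqsub} is the triple of a marking of $G$ with first entry $(s_1^ts)^j$. It also shows that every marking with this first entry has a triple of that shape. For $0\leq t\leq d$ and $1\leq j\leq d$ the elements $(s_1^ts)^j$ represent the cosets of $P_2$ outside $P_1$. By (G1), these cosets are the conjugacy classes in $G\setminus P_1$. So every marking is conjugate to one of those considered, and Proposition \ref{propmark} completes the proof.
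\end{proof}

The edges of $\G_p$ can be read off from the construction, since $L_a/\langle z\rangle=\O/\p^{N-1}$.

\begin{corollary}\label{corparent}
If $m>6p-18$, then the parent of $G(f,a,b)$ is $G(f\bmod\p^{N-1},0,0)$. The mainline group of order $p^m$ is $G(0,0,0)$.
\end{corollary}

\section{Normal forms}\label{secnf}

\noindent The aim of this section is to prove Theorem \ref{thmB}. We first linearise the action of $\U_2$. By Lemma \ref{lemforms}b), the ring $R=\O[W]/(Wg(W))$ acts on $M$. Let $R_n$ be its ideal generated by the $\kappa^iW^j$ with $i+2j\geq n$.

\begin{lemma}\label{lemlin}
If $x\in\p^2$, then $\lambda(x)$ acts on $M$ as an element of $R_2$. There is $\epsilon\in1+R_1$ such that $f^{\exp x}-f=\epsilon\,\lambda(x)f$ for all $f\in M$.
\end{lemma}

\begin{proof}
Put $u=\exp x$. Choose polynomials $\tilde x$ and $\tilde u$ divisible by $(T-1)^2$ and congruent to $1$ modulo $T-1$, respectively, with $\tilde x(\theta)=x$ and $\tilde u(\theta)=u$. Define
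\[\lambda=\tilde x(X)+\tilde x(Y)-x\in R_2,\qquad\rho=u^{-1}\tilde u(X)\tilde u(Y)\in R.\]
Then $\lambda(x)f=\lambda f$ and $f^u=\rho f$.

Evaluation at $W=0$ and at the $w_v$ embeds $R$ in $\O^{\ell+1}$. It corresponds to setting $(X,Y)=(1,\theta)$ and $(X,Y)=(\theta^v,\theta^{1-v})$. Comparing these values gives $\rho=\exp\lambda$.

As $g_i\in\p^{2(\ell-i)}$, we have $R_n=\bigoplus_{j=0}^\ell\p^{\max\{0,n-2j\}}W^j$. So $R_{n+d}=pR_n$ for $n\geq2\ell$. If $p^i$ divides $n!$ and $i\geq1$, then $n-1\geq di$, and hence $\lambda^{n-1}\in R_{n-1+di}=p^iR_{n-1}$. It follows that $\lambda^{n-1}/n!\in R_{n-1}$ for all $n\geq2$. We can take $\epsilon=\sum_{n\geq1}\lambda^{n-1}/n!$.
\end{proof}

Given this lemma, part b) below is the usual echelon argument for a $p$-group that stabilises a flag; compare \cite{Sch00}.

\begin{proof}[Proof of Theorem \ref{thmB}]
a) The Jacobiator is determined by its values on $(\kappa^i,\kappa^j,\kappa^l)$ with $0\leq i<j<l$, and here $i+j+l\geq3$. By \eqref{eqJ}, it depends only on $f$ modulo forms of weight at least $N-k-3$, that is, on the head.

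The head involves at most $N-2k-3\leq2p-10$ weights. Each of them carries $\ell$ digits, since $k\geq d$; in particular $\eta$ is not involved. This gives the bound $\ell(2p-10)=(p-3)(p-5)$. Replacing $m$ by $m+2d$ replaces $k$ by $k+d$ and $N$ by $N+2d$. The $\O$-valued form defined by a given sequence of head digits is then multiplied by $\pi^d=-p$, and its Jacobiator is multiplied by $p^2$. As $\p^{N+2d}=p^2\p^N$, admissibility is unaffected.

b) Let $M_i$ be the subgroup of forms whose first $i$ digits vanish. Then $R_1M_{i-1}\subseteq M_i$. So $\lambda(x)f\bmod M_i$ depends only on $f\bmod M_{i-1}$, which proves the first claim.

The unit $\theta$ acts trivially, so we need only consider $\U_2$. Suppose that $\lambda(x)f$ has leading position $i$. By Lemma \ref{lemlin} we have $f^{\exp(nx)}\equiv f+n\lambda(x)f\bmod M_i$ for $n\in\Z$. A suitable $n$ clears the $i$-th digit and keeps the earlier ones. Doing this for $i=1,2,\ldots$ produces a reduced form in the orbit.

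Now suppose that $f$ and $f^{\exp x}$ are reduced and distinct. By Lemma \ref{lemlin}, the first position in which they differ is the leading position of $\lambda(x)f$. It is bound for $f$, and hence for both forms by the first claim. So both digits in this position vanish, a contradiction.

c) For $u_0\in\omega(\F_p^\times)$ and $u_1\in\U_1$ we have $f^{u_0u_1,j}=(f^{u_0,j})^{\sigma_j^{-1}(u_1)}$, and $u_1$ does not affect $q'$ in \eqref{eqsub}. The first two claims therefore follow from b) and Theorem \ref{thmA}.

By Proposition \ref{propmark}, $|\Aut(G)|$ is the number of markings with triple $(f,a,b)$. By Lemma \ref{lemlin}, the $\U_1$-orbit of $f$ has size $|\T_f|$. So each of the $\varepsilon$ substitutions accounts for $p^{N-2}/|\T_f|$ classes $u\in\U/\U_{N-1}$ that return the triple. Each class lifts to $p$ units $\tilde u$ in Lemma \ref{lemuj}, and the first entry $(s_1^ts)^j$ has $p^{N-1}$ conjugates. The total is $\varepsilon p^{2N-2}/|\T_f|$.
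\end{proof}

The proofs of b) and c) work equally well for any other choice of bases of the layers $M(r)/M(r+1)$.

\section{The 5-groups of maximal class}

\noindent In this section $p=5$ and $m\geq16$. Put $S=S_2$, so that $S(1,\theta)\equiv2\pi\bmod\p^2$. Define a form $\zeta$ by
\[\zeta(\theta^i,\theta^j)=2(j-i)^3\kappa^{N-1}.\]
It is well defined because $\sum_{j\in\F_5}j^3=0$, and $\nu(\zeta)=1$ by \eqref{eqOmega}. Hence $M$ consists of the forms $f=xS+\nu\zeta$ with $x\in\p^k/\p^{N-1}$ and $\nu=\nu(f)\in\F_5$. All of them are admissible by Theorem \ref{thmB}a). We take digits with respect to the forms $\pi^iS$ and $\zeta$, and we write $x_i$ for $\omega(x_i)$.

\begin{theorem}\label{thmlist}
For $m\geq16$, the groups of maximal class of order $5^m$ are the groups $G(xS+\nu\zeta,a,b)$ with the following parameters.
\begin{enumerate}
\item[(I)] $x=0$, and $(\nu,a,b)$ is $(0,0,0)$, or $(0,0,1)$, or $(0,a,0)$ with $a\neq0$, or $(1,0,b)$.
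\item[(II)] $x=\pi^{m-2-e}(1+x_1\pi+x_2\pi^2+x_5\pi^5)$ with $1\leq e\leq m/2$ and $x_i\in\F_5$, where
\begin{itemize}
\item $x_i=0$ for $i\geq e$, and $x_2=0$ unless $e=3$ and $\nu=3$;
\item $x_1=0$ if $e=2$ and $\nu\neq0$;
\item $\nu=0$ if $e=1$ or $e=m/2$;
\item $a=0$ or $\nu=b=0$, unless $e=m/2$.
\end{itemize}
\end{enumerate}
Two of these groups are isomorphic if and only if their parameters are related, for some $j\in\F_5^\times$, as follows. In {\rm(I)}, $(0,a,0)\mapsto(0,j^{2-m}a,0)$ and $(1,0,b)\mapsto(1,0,j^{2m}b)$, and the other two triples are fixed. In {\rm(II)}, $e$ is fixed and
\begin{equation}\label{eqj}
(x_i,\nu,a,b)\mapsto(j^{-i}x_i,\ j^{-e-1}\nu,\ j^{2-m}a,\ j^{e+1-2m}b).
\end{equation}
\end{theorem}

\begin{proof}
Let $r$ be the valuation of $x$, with $r=N-1$ if $x=0$, and put $e=N-1-r$. The condition $r\geq k$ means that $e\leq m/2$. Write $x=\sum_{i<e}x_i\pi^{r+i}$.

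\emph{Step 1: reduced forms.} We have $\lambda(\pi^i)S=(\omega(2)^i+(-1)^i-1)\pi^iS$ and $\omega(2)\equiv7\bmod25$. The coefficient is $-1$ for $i=2$, a unit for $i=3,4$, and $5$ times a unit for $i=5$.

The form $\zeta$ has weight $N-4$, and $\lambda(\p^i)$ raises weights by $i$. By \eqref{eqnu}, $\lambda(\p^3)\zeta=0$, and $\lambda(\pi^2)\zeta=\lambda(\kappa^2)\zeta$ is a multiple of $S$. Its value at $(1,\theta)$ is
\[\zeta(\kappa^2,\theta)+\zeta(1,\kappa^2\theta)=(0+24)\kappa^{N-1}=-\kappa^{N-1},\]
so it equals $2\pi^{N-2}S$. Therefore $\T_f$ is the $\Z_5$-span of
\[(-\pi^2x+2\nu\pi^{N-2})S,\qquad\pi^3xS,\qquad\pi^4xS,\qquad\pi^9xS.\]
The digit $\nu$ is never bound. If the first generator has a coefficient of valuation $r+2$, then the four valuations are distinct modulo $4$. So the bound digits $x_i$ are those with $i\in\{2,3,4\}$ or $i\geq6$. The same conclusion holds if $\nu=0$. The remaining cases have $\nu\neq0$ and $e\leq3$:
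\begin{itemize}
\item if $e=3$ and $\nu=3x_0$, then $\T_f=0$;
\item if $e=2$, then $x_1$ is bound;
\item if $e\leq1$, then the reduction of $f$ is $\nu\zeta$.
\end{itemize}

\emph{Step 2: the shear for $e<m/2$.} The form $\partial f$ has weight at least $2r-1>N-4$. So $\partial f=x'S$ with $x'\in\p^{2r-1}$, and $q$ has degree at most $2$. As $m\geq16$, we have $r\geq7$. Thus the shear changes only digits $x_i$ with $i\geq6$, and these are bound. It therefore fixes the reduction of $f$ and merely translates the argument of $q$.

If $\nu\neq0$, then a unique $t$ achieves $a=0$. If $\nu=0\neq a$, then a unique $t$ achieves $b=0$. If $\nu=a=0$, then $t$ has no effect.

\emph{Step 3: the shear for $e=m/2$.} Here $N=2r+3$. Let $\Delta_{ijl}(y,y',y'')$ be the determinant whose rows are the images of $(y,y',y'')$ under $\sigma_i,\sigma_j,\sigma_l$. The Vandermonde formula gives
\begin{equation}\label{eqdet}
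\begin{aligned}
\Delta_{ijl}(\kappa^{-1},1,\kappa)&\equiv\delta:=(j-i)(l-i)(l-j)/(ijl)&&\bmod\p,\\
\Delta_{ijl}(\kappa^{-1},\kappa,\kappa^2)&\equiv\delta\,(ij+il+jl)\kappa^2&&\bmod\p^3.
\end{aligned}
\end{equation}
Expanding the definition gives $J_{xS}=x\sigma_4(x)\Delta_{123}$; compare \cite{EKS2}. For $(i,j,l)=(1,2,3)$ the number $\delta$ is a unit and $ij+il+jl\equiv1\bmod5$, whereas $w_2\equiv3\kappa^2\bmod\p^3$. So $\xi_1(\partial f)-w_2\xi_0(\partial f)$ has valuation exactly $2r+2=N-1$. By Lemma \ref{lemforms}a), $\nu(\partial f)\neq0$. Hence a unique $t$ achieves $\nu=0$, and $a$ and $b$ remain arbitrary.

\emph{Step 4: the remaining substitutions.} After Steps 2 and 3 it suffices to consider \eqref{eqsub} with $t=0$ and $u\in\omega(\F_5^\times)$. These substitutions map reduced forms to reduced forms, by
\[(x,\nu,a,b)\mapsto(u\sigma_j^{-1}(x),\ \bar uj^{-N}\nu,\ j^{1-N}a,\ \bar u^{-1}j^{2-N}b).\]
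If $x\neq0$, then we can arrange $x_0=1$. This is preserved exactly if $\bar u=j^r$, which gives \eqref{eqj}. If $x=0\neq\nu$, then we can arrange $\nu=1$, which is preserved exactly if $\bar u=j^N$. If $x=\nu=a=0\neq b$, then we can arrange $b=1$. The theorem now follows from Theorem \ref{thmB}c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
a) We count the orbits of $\F_5^\times$. For $2\leq e<m/2$ there are $29$ triples $(\nu,a,b)$, namely $25$ with $a=0$ and four others. An element $j$ fixes $5^{\alpha+\beta}+4\gamma$ of them, where $\alpha,\beta,\gamma\in\{0,1\}$ indicate whether $j^{e+1}$, $j^{e+1-2m}$ and $j^{m-2}$ equal $1$. This gives the number $c(e)$ of orbits with $x_1=x_2=x_5=0$ in the table below. The first row counts the groups in (I) and those with $e=1$.
\[\begin{array}{l|ccc}
&m\text{ odd}&m\equiv0\bmod4&m\equiv2\bmod4\\\hline
c_0&12&14&18\\
c(e),\ e\text{ even}&8&9&11\\
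c(e),\ e\equiv1\bmod4&16&15&17\\
c(e),\ e\equiv3\bmod4&16&27&29
\end{array}\]
The action is free where $(x_1,x_5)\neq(0,0)$. This contributes $9$ further orbits for $e=2$, then $49$ for $e=3$, then $29$ for each of $e=4,5$, and $6\cdot29=174$ for each $e\geq6$. For $e=3$ there are also $10$ orbits with $x_1=0\neq x_2$.

For $e=m/2$ there are $6\cdot25+c_1$ orbits, where $c_1$ counts the orbits on the pairs $(a,b)$. We have $c_1=8$ if $m\equiv0\bmod4$, and $c_1=15$ or $25$ if $m\equiv2$ or $6\bmod8$, respectively. With $E=\lfloor(m-1)/2\rfloor$, the number of groups is
\[c_0+\sum_{e=2}^Ec(e)+126+174(E-5),\]
plus $150+c_1$ if $m$ is even. Summing gives the stated values.

b) By Corollary \ref{corparent}, the parent of a group in (II) with $e\geq2$ is obtained by lowering $e$ and $m$ by one, dropping the digit $x_{e-1}$ and setting $\nu=a=b=0$. All other groups have their parent on the mainline. So a group in (II) has depth $e$ in $\B_5(n)$ with $n=m-e$, and the condition $e\leq m/2$ reads $e\leq n$.

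For $e<n$, the parameters, their identifications and the parent map depend only on $e$ and on $n\bmod4$. For $e\geq6$, the parameters and their identifications depend only on $e\bmod4$, on $n\bmod4$, and on whether $e=n$, and for $e\geq7$ the parent map keeps $x_1$ and $x_5$. Both isomorphisms follow.
\end{proof}

\appendix

\section{Examples}\label{appex}

\noindent We show that the shear gives new isomorphisms between frame groups. Let $p=7$ and $i\geq2$. Put $x=7^i$, $r=6i$ and $N=2r+3$, and let $f$ be the reduction of $F=xS_3$ modulo $\p^N$.

As $F$ has weight at least $r$, the form $f$ is admissible, and $\nu(f)=\nu(\partial f)=0$ by \eqref{eqnu}. The element $F(1,F(1,\kappa))$ has valuation $2r+1<N$, so $P_1$ has class $3$. The triple $(f,0,0)$ has power polynomial $0$. By Theorem \ref{thmA}, the two frame groups $G(f,0,0)$ and $G(f+\partial f,0,0)$ are isomorphic.

Expanding the definition gives $J_F=x^2(\Delta_{125}-\Delta_{134})$. Both determinants have $\delta\equiv4\bmod7$ in \eqref{eqdet}. Hence
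\[\xi_0(\partial f)\in\p^{2r+1},\qquad\xi_1(\partial f)\equiv4(17-19)x^2\kappa^2\not\equiv0\bmod\p^N.\]
So $f+\partial f$ does not satisfy $\xi_1=w_3\xi_0$. Every form $f^{u,j}$ is a multiple of $S_3$ and does satisfy this equation. Thus no unit and Galois automorphism map $f$ to $f+\partial f$.

\section{Notation}

{\small\noindent
\begin{tabular}{@{}lp{12.5cm}}
$d,\ \ell,\ N,\ k$&$p-1$, \ $(p-3)/2$, \ $m-1$, \ $\lceil m/2\rceil-p+3$\\
$\kappa,\ \pi$&the uniformisers $\theta-1$ and $(-p)^{1/d}$ of $\O=\Z_p[\theta]$\\
$M,\ M(r)$&the $\O/\p^N$-valued forms of weight at least $k$, and of weight at least $r$\\
$W,\ \xi_i$&$(Wf)(y,y')=f(\kappa y,\kappa y')$ and $\xi_i(f)=f(\kappa^i,\kappa^{i+1})$\\
$\nu(f)$&the obstruction in $\F_p$ to lifting $f$ to an $\O$-valued form\\
$J_f,\ \partial f$&the Jacobiator, and $J_F(\kappa^{-1},\cdot,\cdot)\bmod\p^N$\\
$q$&the power polynomial, with $(s_1^\tau s)^p=q(\tau)z$\\
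$\T_f$&the span of the forms $\lambda(x)f$ with $x\in\p^2$
\end{tabular}}

\end{document}
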